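\documentclass{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A Gross--Zagier formula for conifold periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured formula for the height of the mixed period matrix of the quintic at the conifold point. It involves $\log 5$ and the central derivative of the $L$-function of a newform of weight four. We obtain formulas of the same shape for nine further hypergeometric families of Calabi-Yau threefolds. The idea is to fiber out the volume of the threefolds instead of their periods. This turns the height into a CM value of a higher Green function, which we compute by the Rankin--Selberg method.
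\end{abstract}

\maketitle

\section{Introduction}

Our main example is the family of quintics
\[
x_1^5+x_2^5+x_3^5+x_4^5+x_5^5-5\psi\,x_1x_2x_3x_4x_5=0 .
\]
Schoen \cite{Schoen} attached to its conifold fiber $\psi=1$ the newform $f=q+q^2+7q^3-7q^4+\cdots\in S_4(\Gamma_0(25))$. The limit $\psi\to1$ gives a mixed period matrix with nine interesting entries $w_\pm,e_\pm,a_\pm,b,c,d$. Following the numerical work in \cite{BKSZ}, B\"onisch, Golyshev and Klemm \cite{BGK} proved that all nine are integrals of modular forms of level $50$. The entry $c$ appears there as a regularized integral, between two CM points, of a meromorphic form with non-zero residues. It enters the height
\begin{equation}\label{eq:height}
H=1+\frac{b\,a_--c\,w_-}{2\pi i\sqrt5\,w_-}=-2.538\ldots,
\end{equation}
for which B\"onisch \cite{Thesis} found numerically
\begin{equation}\label{eq:main}
H=-\frac53\log5-\frac{125}{6}\,\frac{2\pi i\sqrt5\,L'(f\otimes\chi,2)}{w_-},\qquad \chi=\Bigl(\frac{\cdot}{5}\Bigr).
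\end{equation}
This identity is left open in \cite[\S5]{BGK}. We prove it in Theorem \ref{thm:quintic}.

The height makes sense for all fourteen hypergeometric families, as the constant term of the Weil--Petersson metric at the conifold point. For ten of them, including the four hypersurfaces in weighted projective spaces, Theorem \ref{thm:general} gives
\[
H=r_2\log2+r_3\log3+r_5\log5+\frac{r\sqrt N}{\pi^4\,\|F\|^2}\,\frac{d}{ds}\Bigl(L(g,s)L(g\otimes\eps,s)\Bigr)\Big|_{s=2},\qquad r_p\in\Q,\ r\in\Q^\times .
\]
Here $N\in\{2,3\}$, $\eps$ is the character of $\Q(\sqrt{-N})$, $F$ is the cusp form obtained by fibering out, and $g$ is a quadratic twist of the newform underlying $F$. The other four families are not covered; see Section \ref{sec:outlook}.

Heights of limit mixed Hodge structures of nodal degenerations are related to Beilinson--Bloch heights, modulo logarithms of primes, in \cite{Beilinson,BdJS}. Heights of CM cycles on Kuga--Sato varieties are related to derivatives of $L$-functions by Zhang \cite{Zhang} and, at arbitrary level, by Qiu \cite{Qiu}. To deduce \eqref{eq:main} from these results one would need an explicit correspondence and the local heights at the bad primes. We use no algebraic cycles. Fibering out goes back to \cite{GoZ}, and the underlying hypergeometric identities to \cite{DM}. The link between regularized inner products and higher Green functions is due to Bringmann, Kane and von Pippich \cite{BKP}. Our Rankin--Selberg computation follows Gross and Zagier \cite[Ch.~IV]{GZ}, in a vector-valued form close to \cite{BEY}.

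In Section \ref{sec:height} we define $H$ through the volume. In Section \ref{sec:fiber} we fiber out the volume and obtain a Green function, which we evaluate in Section \ref{sec:RS}. In Section \ref{sec:quintic} we determine all constants for the quintic. Appendix \ref{app} lists the modular forms for the ten families. We write $\e(t)=e^{2\pi it}$, $q=\e(\tau)$ and $y=\Im\tau$, and $d^2v$ denotes Lebesgue measure on $\C$.

\section{The height associated with the conifold fiber}\label{sec:height}

Let $\mathcal L=\Theta^4-z\prod_{j=1}^4(\Theta+a_j)$, with $\Theta=z\frac{d}{dz}$, $a_3=1-a_2$ and $a_4=1-a_1$, be one of the fourteen operators. The conifold point is $z=1$, and we put $\delta=1-z$. The monodromy is irreducible, so up to a scalar there is one single-valued Hermitian form $\V(z)$ in the solutions. It is the volume $i\int\Omega\wedge\overline\Omega$, and $-\partial\bar\partial\log\V$ is the Weil--Petersson metric. We define $\varkappa$ and the \emph{height} $H$ by
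\begin{equation}\label{eq:defH}
\partial_z\partial_{\bar z}\log\V=\varkappa\,(\log|\delta|+H)+o(1)\qquad(\delta\to0).
\end{equation}

For the quintic we use the symplectic basis $\Pi$ of \cite[\S2]{BGK}, whose variable is our $z/5^5$. It is shown there that, up to terms of order $\delta^2$ (and $\delta^2\log\delta$ in $\Pi_1$),
\[
\Pi_1=b+c\,\delta-2\pi i\sqrt5\,\delta\log\delta,\quad \Pi_2=w_++a_+\delta,\quad \Pi_3=\tfrac12\Pi_2+w_-+a_-\delta,\quad \Pi_4=-k\,\delta ,
\]
where $k=4\pi^2\sqrt5$. The numbers $w_+,a_+$ are real, $w_-,a_-,b,c$ are purely imaginary, and $w_+a_--w_-a_+=kb$. Hence $\V=-\Im(\overline\Pi_1\Pi_4+\overline\Pi_2\Pi_3)$ equals
\[
iw_+w_-+2iw_+a_-\Re\delta+\Re(\mathrm{const}\cdot\delta^2)+\bigl(40\pi^3\log|\delta|+ia_+a_-+ikc\bigr)|\delta|^2+O(|\delta|^3\log|\delta|).
\]
It follows that $\V\,\partial\bar\partial\log\V=40\pi^3(\log|\delta|+1)-ik(ba_--cw_-)/w_-+o(1)$. So \eqref{eq:defH} agrees with \eqref{eq:height}, and
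\begin{equation}\label{eq:kappa5}
\varkappa=40\pi^3/(iw_+w_-).
\end{equation}

\section{Fibering out the volume}\label{sec:fiber}

\subsection*{The two factors}
Let $N\in\{2,3\}$. Let $\Gamma\supset\Gamma_0(N)$ be generated by $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $S=N^{-1/2}\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$, and put
\[
\upsilon=\Bigl(\frac{\eta(N\tau)}{\eta(\tau)}\Bigr)^{24/(N-1)},\qquad C=N^{6/(N-1)},\qquad X=\frac{4C\upsilon}{(1+C\upsilon)^2},\qquad E=\frac{\upsilon'}{2\pi i\,\upsilon}.
\]
The Hauptmodul $X$ takes the values $0$, $1$, $\infty$ at the cusp, at the fixed point $\tau_0=i/\sqrt N$ of $S$, and at the elliptic point of order $2N$. Classically,
\[
E={}_3F_2\bigl(\tfrac12-\tfrac1{2N},\tfrac12,\tfrac12+\tfrac1{2N};1,1;X\bigr),\qquad E|_2S=-E,\qquad X'=2\pi i\,XE\sqrt{1-X},
\]
and $E,\tau E,\tau^2E$ span the solutions of this hypergeometric equation.

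For $M\ge2$ and $\ell=\varphi(M)$, consider also the operator
\begin{equation}\label{eq:Y}
\prod_{k=0}^{\ell-1}\Bigl(\Theta-\frac k\ell\Bigr)-w\prod_{0<j<M,\ (j,M)=1}\Bigl(\Theta+\frac jM\Bigr),\qquad\Theta=w\frac{d}{dw}.
\end{equation}
The Hadamard product of its holomorphic solution with the above ${}_3F_2$ is the holomorphic solution of $\mathcal L$ in the following ten cases:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc|ccc}
N&2&2&2&2&2&2&2&3&3&3\\
M&2&3&4&5&6&8&10&2&3&6\\ \hline
a_1,a_2&\frac14,\frac12&\frac14,\frac13&\frac14,\frac14&\frac15,\frac25&\frac16,\frac14&\frac18,\frac38&\frac1{10},\frac3{10}&\frac13,\frac12&\frac13,\frac13&\frac16,\frac13
\end{array}
\]
In these cases \eqref{eq:Y} has finite irreducible monodromy with rational traces \cite{BH}. The local monodromy at $w=1$ is a reflection, coming from the exponent $-\frac12$. The one at $w=0$ has order $\ell$, which divides $2N$. Let $Y(w)$ be a vector of solutions for which the monodromy is unitary. Then
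\[
F=E^2\sqrt{1-X}\;Y(1/X)
\]
is a cusp form with $F|_4\gamma=\rho(\gamma)F$ for a unitary irreducible representation $\rho$ of $\Gamma$. The eigenvalues of $\rho(T)$ are the primitive $M$-th roots of unity, and $-\rho(S)$ is a reflection. Let $\omega$ be a unit vector fixed by $\rho(S)$, and put
\[
\phi(\gamma)=\langle\rho(\gamma)\omega,\omega\rangle,\qquad\|F\|^2=\int_{\Gamma\backslash\mathfrak H}|F|^2y^2\,d^2\tau .
\]
Near $v=0$ the $\omega$-component of $Y(e^v)$ is $v^{-1/2}Y_0(v)$ with $Y_0$ holomorphic, and the orthogonal component is holomorphic. We put $\mu=|Y_0(0)|^2$.

\subsection*{The height as a Green function}
Let $Q_1(t)=\frac t2\log\frac{t+1}{t-1}-1$ be the Legendre function and $d$ the hyperbolic distance. Define
\[
\G=\sum_{1\ne\gamma\in\Gamma_0(N)/\pm1}\phi(\gamma)\,Q_1\bigl(\cosh d(\tau_0,\gamma\tau_0)\bigr),\qquad\lambda=\frac{4\pi^2}{N}E(\tau_0)^2 .
\]

\begin{proposition}\label{prop:green}
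The space $S_4(\Gamma,\rho)$ is spanned by $F$, and \eqref{eq:defH} holds with
\[
H=2-\log(4\lambda)-2\G,\qquad\varkappa=\frac{\mu}{16\pi^3\|F\|^2}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the volume is a convolution.} For $z\ne0,1,\infty$ consider the form $(1,\tau,\tau^2)E\otimes Y(z/X)\,dX/X$ on the $X$-line. It has values in a local system of rank $3\ell$. At $X=0,\infty,1,z$ the local invariants have codimensions $3\ell$, $2\ell+1$, $\ell$, $3$. So the parabolic cohomology has dimension $3\ell+(2\ell+1)+\ell+3-6\ell=4$. For $z=1$ the last two codimensions are replaced by the single number $\ell+1$, and the dimension is $2$. By the Eichler--Shimura isomorphism this gives the first claim.

Our form is holomorphic and square integrable. It therefore defines a parabolic class, and its $L^2$-norm is a flat Hermitian form in its four periods \cite{Zucker}. One period, over a circle $|z|<|X|<1$, is the Hadamard product. As $\mathcal L$ is irreducible of order four, the periods are exactly its solutions. Writing $X=e^{-v}$ and $z=e^{-\zeta}$, we may therefore take
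\[
\V=\int_{\C/2\pi i\Z}A(v)\,B(v-\zeta)\,d^2v,\qquad A=y^2|E|^2,\quad B(v)=|Y(e^v)|^2 .
\]
We may use $\zeta$ in place of $\delta$ in \eqref{eq:defH}. Put $G=E^2\sqrt{1-X}\,(\Theta Y)(1/X)$. At $\zeta=0$ we have $\V=4\pi^2\|F\|^2$ and $\partial_\zeta\V=-4\pi^2\langle G,F\rangle$, the latter as a principal value.

\emph{Step 2: the singularity of the volume.} Let $\xi=(\tau-\tau_0)/(\tau-\bar\tau_0)$. From $dv=-2\pi iE\sqrt{1-X}\,d\tau$ we get
\[
A(v)=\frac{(1-|\xi|^2)^2}{16\pi^2\,|1-e^{-v}|}\,\Bigl|\frac{dv}{d\xi}\Bigr|^2 .
\]
Near $v=0$, $\xi^2$ is a holomorphic function of $v$ with a simple zero. It follows that $|v|\sim\lambda|\xi|^2$ and that $A(v)+|v|/2\pi^2$ is of class $C^{1,1}$.

By analytic continuation in the exponent $-\frac12$, the distribution $\partial\bar\partial B$ is the Hadamard finite part of $|\Theta Y|^2$. Near $0$ it is the sum of the finite part of $\mu/4|v|^3$, a principal value kernel of order $|v|^{-2}$, and an integrable function. The convolution of each term with a $C^{1,1}$ function is continuous, and so is the convolution of the last two terms with a Lipschitz function. The only discontinuous contribution to $\partial\bar\partial\V$ thus comes from $-\mu/2\pi^2$ times
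\begin{equation}\label{eq:model}
\int_{|v|<R}\frac{|v|}{|v-\zeta|}\,d^2v=\pi R^2+\frac\pi2|\zeta|^2\Bigl(\log\frac{4R}{|\zeta|}-1\Bigr)+O(|\zeta|^4).
\end{equation}
To obtain \eqref{eq:model}, start from the beta integral
\[
\int_\C\frac{|v|^{2a-2}}{|v-1|}\,d^2v=\pi\,\frac{\Gamma(a)\Gamma(\frac12-a)}{\Gamma(1-a)\Gamma(\frac12+a)}\qquad(0<a<\tfrac12).
\]
Subtract the part $|v|>R/|\zeta|$, where $|v-1|^{-1}$ has angular mean $|v|^{-1}(1+\frac14|v|^{-2}+\cdots)$, and continue to $a=\frac32$.

We now let $\zeta\to0$ and then $R\to0$, and find
\begin{equation}\label{eq:laplace}
\partial_\zeta\partial_{\bar\zeta}\V=\frac{\mu}{4\pi}\Bigl(\log\frac{|\zeta|}{4}+2\Bigr)+4\pi^2\|G\|^2_{\rm reg}+o(1).
\end{equation}
Here $\|G\|^2_{\rm reg}$ is the constant term in the expansion, in $R^{-1}$ and $\log R$, of the Petersson integral over $|v|>R$. The cut-off $|\xi|^2>R/\lambda$ gives the same value, since the difference has angular mean $o(1)$.

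\emph{Step 3: the regularized norm.} At $\tau_0$ we have $G\,d\tau^2=\pm\frac{Y_0(0)}{2\pi^2}\,\omega\,(d\xi/\xi)^2+O(1)\,d\xi^2$. There is no simple pole because of the symmetry under $S$. Hence $G\mp\frac{Y_0(0)}{2\pi^2}\mathcal P$ is a multiple of $F$, where
\[
\mathcal P\,d\tau^2=\sum_{\gamma\in\Gamma_0(N)/\pm1}\rho(\gamma)^{-1}\omega\;\gamma^*(d\xi/\xi)^2 .
\]
Unfolding and averaging over rotations gives $\langle\mathcal P,F\rangle=0$. Therefore
\begin{equation}\label{eq:proj}
\|G\|^2_{\rm reg}-\frac{|\langle G,F\rangle|^2}{\|F\|^2}=\frac{\mu}{4\pi^4}\,\|\mathcal P\|^2_{\rm reg}.
\end{equation}
Unfolding one factor of $\|\mathcal P\|^2$ gives $\frac18\sum_\gamma\phi(\gamma)I_\gamma$, where
\[
I_\gamma=\mathrm{p.v.}\int_{|\xi|<1}\frac{(1-|\xi|^2)^2}{\bar\xi^2}\,\frac{(1-|a|^2)^2}{(\xi-a)^2(1-\bar a\xi)^2}\,d^2\xi,\qquad a=\xi(\gamma^{-1}\tau_0).
\]
The interchange is justified because, away from its pole, each term of $\mathcal P$ decays like $e^{-2d}$ in the invariant norm.

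With the cut-off $|\xi|>\epsilon$, the term $\gamma=1$ is $\pi(\epsilon^{-2}+4\log\epsilon)+o(1)$. For $\gamma\ne1$ note that
\[
\frac{(1-|\xi|^2)^2}{\bar\xi^2}=\partial_{\bar\xi}\,u,\qquad u=\xi\bigl(|\xi|^2-|\xi|^{-2}-2\log|\xi|^2\bigr),
\]
and that $u$ vanishes on $|\xi|=1$. By Stokes' theorem only the point $a$ contributes, and
\[
I_\gamma=-\pi\Bigl(\partial_\xi u(a)+\frac{2\bar a\,u(a)}{1-|a|^2}\Bigr)=-4\pi\,Q_1\Bigl(\frac{1+|a|^2}{1-|a|^2}\Bigr).
\]
The argument of $Q_1$ is $\cosh d(\tau_0,\gamma\tau_0)$. With $\epsilon^2=R/\lambda$ we get $\|\mathcal P\|^2_{\rm reg}=-\frac\pi4(\log\lambda+2\G)$. Now \eqref{eq:laplace} and \eqref{eq:proj} give
\[
\V\,\partial\bar\partial\log\V=\frac{\mu}{4\pi}\bigl(\log|\zeta|+2-\log(4\lambda)-2\G\bigr)+o(1).\qedhere
\]
\end{proof}

\section{The height and the central derivative}\label{sec:RS}

\subsection*{The congruence structure}
In Appendix \ref{app} we give, for each family, a linear combination $h=\sum c_nq^{n/M}$ of the components of $F$ with the following properties. It is modular for a congruence subgroup, $c_n\in\Q$, $c_1=1$, and the $\Q$-span $W_\Q$ of the translates $h(\tau+k)$, $k\in\Z$, is stable under $S$. The space $W=W_\Q\otimes\C$ has the basis $F_m=\sum_{n\equiv m}c_nq^{n/M}$, $m\in(\Z/M)^\times$.

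By Shimura \cite{Shimura}, $GL_2(\mathbb A_f)$ acts $\Q$-linearly on congruence forms of weight four with coefficients in $\Q^{\rm ab}$. The group $GL_2^+(\Q)$ acts by the slash operator, and $d(u)=\diag(1,u)$, $u\in\widehat\Z^\times$, acts on the coefficients by the Galois action. Let
\[
\R=\Bigl\{\begin{pmatrix}a&b\\Nc&d\end{pmatrix}:a,b,c,d\in\Z\Bigr\},\qquad n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix}.
\]
The group $\widehat\R^\times$ is generated by the $n(u)$, the $d(u)$ and their conjugates under $S$, so it preserves $W_\Q$. The kernel of reduction modulo $M$ is generated by those among these elements that are $\equiv1\bmod M\widehat\R$, so it acts trivially. Putting $\sigma(x)h'=h'|x^{-1}$, we obtain compatible actions $\sigma$ of $(\R/M\R)^\times$ and of $S$ on $W$, defined over $\Q$.

The Hecke operators $T_p$, $p\nmid NM$, commute with these actions. Since $S_4(\Gamma,\rho)=\C F$, they act on $W$ by scalars. So $h(M\tau)$ is an eigenform of level $NM^2$ with rational coefficients. Its character is trivial, because a newform with real coefficients and non-trivial character has odd weight \cite{Ribet}. Thus $\sigma$ is trivial on scalars.

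As $d(u)$ fixes $h$, the vectors $e_m=F_{-m}$ satisfy
\[
\sigma(n(u))e_m=\e(mu/M)\,e_m,\qquad\sigma(d(u))e_m=e_{mu}.
\]
They are therefore orthonormal for an invariant inner product, and from now on we take $F=(F_m)_m$. We also write $\omega$ for a unit vector of $W$ fixed by $\sigma(S)$, and put
\[
\Phi(x)=\langle\sigma(x)\omega,\omega\rangle=\tfrac12\operatorname{tr}\bigl(\sigma(x)(1+\sigma(S))\bigr)\in\Q .
\]
On $\Gamma_0(N)$ this is $\phi$. Let $\Phi_m$ be the function on $\R/M\R$ that equals $\Phi$ where $\det x=m$ and vanishes elsewhere.

The next lemma is a variant of Kondo's evaluation of non-abelian Gauss sums \cite{Kondo}. We write $\bar x$ for the adjugate of $x$, and $l(x)=b-c$.

\begin{lemma}\label{lem:fourier}
For all $x'\in\R/M\R$ we have $\displaystyle M^{-2}\sum_{x\in\R/M\R}\Phi_m(x)\,\e\bigl(l(x\bar x')/M\bigr)=\sum_{m'}\rho(S)_{mm'}\Phi_{m'}(x')$.
\end{lemma}

\begin{proof}
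Since $Sd(u)S^{-1}=u\,d(u^{-1})$, the number $\langle\sigma(S)e_m,e_{m'}\rangle=\rho(S)_{mm'}$ depends only on $mm'$. Call it $J(mm')$. We apply
\[
K_m=\sum_{\det x=m}\sigma(x)\,\e(l(x)/M)
\]
to $e_j$. Replacing $x$ by $x\,n(u)$ and averaging over $u$ shows that only the matrices with $a=-j$ contribute. For these,
\[
x=S\,n(c/j)\,S^{-1}\,\diag(-j,-m/j)\,n(-b/j).
\]
The sum over $b$ gives a factor $M$, and the sum over $c$ gives $M$ times the projection onto $\sigma(S)e_j$. Hence $K_me_j=M^2\langle\sigma(S)e_{m/j},e_j\rangle\,\sigma(S)e_j$, that is, $K_m=M^2J(m)\sigma(S)$.

So the Fourier transform of the matrix-valued function $\sigma(x)\mathbf 1_{\det x=m}$ at a unit $x'$ is $J(m\det x')\,\sigma(S)\sigma(x')$. Because $\sum_{m'}|J(m')|^2=1$, these values exhaust its norm. By Parseval's identity the transform vanishes at non-units. It remains to take the $\omega$-coefficient and use $\sigma(S)\omega=\omega$.
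\end{proof}

\subsection*{The Dirichlet series}
Embed $O=\Z[\sqrt{-N}]$ in $\R$ by $\sqrt{-N}\mapsto\sqrt N\,S$. Its elements commute with $S$. Hence $(O/M)^\times$ acts on $\omega$ by a character $\psi$ with values $\pm1$, trivial on $(\Z/M)^\times$. We extend $\psi$ by zero and define
\[
D(s)=\frac12\sum_{x\in O}\psi(x)\,c_{|x|^2}\,|x|^{-2s}.
\]
Being a quadratic ring class character, $\psi$ is a genus character $\psi_0(|x|^2)$. Let $g$ be the twist by $\psi_0$ of the newform underlying $h(M\tau)$. If $N\nmid M$, we choose $\psi_0$ unramified at $N$. Write $L(s)=L(\eps,s)$. By Rankin's identity,
\begin{equation}\label{eq:euler}
D(s)=P(s)\,\frac{L(g,s)\,L(g\otimes\eps,s)}{L(2s-3)},
\end{equation}
where $P$ is a product of Euler factors at the primes dividing $2NM$.

We claim that $P(2)\in\Q^\times$. At $p\mid M$ the factor of $D$ is $1$. Suppose that $N\nmid M$. The $N$-adic component of $S$ acts on $W$ by the Atkin--Lehner eigenvalue of $h(M\tau)$ at $N$. Since $S$ fixes $\omega$, this eigenvalue equals $\psi(\sqrt{-N})$. So the factor of $D$ at $N$ is $L_N(g,s)$ or $(1+N^{2-s})L_N(g,s)$, according as $h(M\tau)$ is new or old at $N$. There remains $p=2$ for $N=M=3$. Here $\psi$ is trivial, $c_2=3$, and the factor $1+3\sum_{k\ge1}c_{4^k}4^{-ks}$ takes the value $2c_2^2/(36-c_2^2)\ne0$ at $s=2$. This proves the claim.

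\begin{theorem}\label{thm:general}
For each of the ten families we have $D(2)=0$, and there are $r_2,r_3,r_5\in\Q$ with
\[
H=r_2\log2+r_3\log3+r_5\log5+\Bigl(\frac{M}{4\pi}\Bigr)^3\,\frac{D'(2)}{\|F\|^2}.
\]
Moreover $L(g,s)L(g\otimes\eps,s)$ vanishes at $s=2$, and $D'(2)$ is its derivative there times an element of $\Q^\times\sqrt N/\pi$.
\end{theorem}

\begin{proof}
The last sentence follows from $D(2)=0$, \eqref{eq:euler} and $L(1)\in\Q^\times\pi/\sqrt N$. For the rest we compute one Petersson product in two ways.

\emph{Step 1: the kernel.} Write $x\in\R$ as $x=\frac12\bigl(\alpha+\beta\diag(1,-1)\bigr)$ with
\[
\alpha=(a+d)+(c-b)\sqrt{-N},\qquad\beta=(a-d)+(b+c)\sqrt{-N}.
\]
This identifies $\R$ with the pairs $(\alpha,\beta)\in O^2$ such that $\alpha\equiv\beta\bmod2$. We extend $\Phi_m$ by zero to $O^2$. We have $4\det x=|\alpha|^2-|\beta|^2$, and $\cosh d(\tau_0,x\tau_0)=\frac12|\alpha|^2-1$ if $\det x=1$.

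For $\alpha\in O/2M$ let $\theta_\alpha=\sum_{\alpha'\equiv\alpha}q^{|\alpha'|^2/4M}$. Poisson summation gives
\[
\theta_\alpha|_1S=\frac1{2Mi}\sum_{\alpha'\in O/2M}\e\bigl([\alpha,\alpha']/2M\bigr)\,\theta_{\alpha'},\qquad[\alpha,\alpha']=\Im(\bar\alpha\alpha')/\sqrt N .
\]
For $\theta$ in the span of these forms define
\[
\mathcal E[\theta]=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\overline{(\theta|_1\gamma^{-1})(\infty)}\;\,y^{s-1}|_3\gamma\qquad(\Re s>\tfrac12).
\]
This is antilinear in $\theta$ and satisfies $\mathcal E[\theta]|_3\gamma=\mathcal E[\theta|_1\gamma]$. Put
\[
\Psi_m=\sum_{\alpha,\beta\in O/2M}\Phi_m(\alpha,\beta)\,\theta_\alpha\,\mathcal E[\theta_\beta].
\]
Clearly $\Psi_m|_4T=\e(m/M)\Psi_m$. Also $[\alpha,\alpha']-[\beta,\beta']=2\,l(x\bar x')$, and summing over $M\R/(2MO)^2$ forces $\alpha'\equiv\beta'\bmod2$. So $S$ replaces $\Phi_m$ by the transform in Lemma \ref{lem:fourier}. Hence $\Psi=(\Psi_m)$ transforms like $F$. Unfolding the Eisenstein series gives
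\begin{equation}\label{eq:unfold}
\langle\Psi,F\rangle=2\,\Gamma(s+2)\,(M/4\pi)^{s+2}\,D(s+2).
\end{equation}

\emph{Step 2: the first Fourier coefficient.} Let $\theta=\sum_\beta\varphi(\beta)q^{|\beta|^2/4M}$ and $r\in\Q$. As $y\to0$, we have $\theta(r+iy)\sim2M\,\mathfrak g(r)/(\sqrt N\,y)$, where $\mathfrak g(r)$ is the mean value of $\varphi(\beta)\e(r|\beta|^2/4M)$ over $O$. This determines the numbers $(\theta|\gamma^{-1})(\infty)$ and gives
\[
\mathcal E[\theta]=\overline{\varphi(0)}\,y^{s-1}-\frac{2Mi}{\sqrt N}\sum_{r\in\Q}\frac{\overline{\mathfrak g(r)}}{\mathfrak c(r)^{2s}}\,\frac{y^{s-1}}{(\tau-r)^3|\tau-r|^{2s-2}} .
\]
Here $\mathfrak c(r)$ is the denominator of $r$, multiplied by $\sqrt N$ if it is prime to $N$. We apply Poisson summation, using
\[
\int_{\mathbb R}\frac{\e(-\nu t)\,dt}{(t+iy)^{s+2}(t-iy)^{s-1}}=\frac{i(2\pi)^{2s+1}}{\Gamma(s+2)\Gamma(s-1)}\int_{u>\max(0,-\nu)}(u+\nu)^{s+1}u^{s-2}e^{-2\pi(2u+\nu)y}\,du .
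\]

The Poincar\'e series for the exponent $1/M$ is a multiple of $F$. Unfolding it gives
\[
\frac{\langle\Psi,F\rangle}{\|F\|^2}=\frac12\Bigl(\frac{4\pi}{M}\Bigr)^3\int_0^\infty a(y)\,e^{-2\pi y/M}y^2\,dy,
\]
where $a(y)$ is the coefficient of $\e(\Re\tau/M)$ in $\Psi_1$. This is legitimate since $\Psi$ has no constant term and decays exponentially at the cusp. The term $y^{s-1}$ occurs only for $\alpha=\pm2$. Comparing with \eqref{eq:unfold}, we obtain
\begin{equation}\label{eq:key}
2\,\Gamma(s+2)\Bigl(\frac M{4\pi}\Bigr)^3\frac{D(s+2)}{\|F\|^2}=\Gamma(s+2)+\Bigl(\frac{2\pi}{M}\Bigr)^{2s}\sum_{\alpha\in O}Z(\alpha,s)\,K\bigl(1-\tfrac14|\alpha|^2,s\bigr),
\end{equation}
where
\begin{align*}
K(\nu,s)&=\frac1{\Gamma(s-1)}\int_{u>\max(0,-\nu)}\frac{(u+\nu)^{s+1}u^{s-2}}{(1+u)^{s+2}}\,du,\\
Z(\alpha,s)&=\frac{2\pi M}{\sqrt N}\sum_{r\in\Q/\Z}\mathfrak c(r)^{-2s}\operatorname*{mean}_{\beta\in O}\ \Phi_1(x)\,\e\Bigl(\frac{r(\det x-1)}{M}\Bigr).
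\end{align*}
Both functions are continued analytically to $s=0$. For small $|s|$ and $\nu\to-\infty$ we have $K=O(|\nu|^{\Re s-2})$, and the Euler product in Step 3 gives $Z=O(|\nu|^{1/2})$. So termwise integration and differentiation are justified near $s=0$.

By partial fractions, the beta integral and integration by parts, respectively,
\begin{equation}\label{eq:K}
\begin{aligned}
K(\nu,s)&=-2Q_1(1-2\nu)\,s+O(s^2)&&(\nu<0),\\
K(0,s)&=\frac{\Gamma(2s)\Gamma(2-s)}{\Gamma(s-1)\Gamma(s+2)}=-\frac12\bigl(1+(\gamma_E-3)s+O(s^2)\bigr),\\
K(\nu,0)&=2\nu-1&&(\nu>0),
\end{aligned}
\end{equation}
where $\gamma_E$ is Euler's constant.

\emph{Step 3: the singular series.} Put $n=4-|\alpha|^2$. The contribution of a single class of $\beta$ modulo $2M$ to the sum over $r$ is an Euler product. Its factor at $p$ is
\begin{equation}\label{eq:local}
\varrho_0\,p^{-s\operatorname{ord}_pN}+\sum_{j\ge1}(\varrho_j-\varrho_{j-1})\,p^{-2js}.
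\end{equation}
Here $p^{-j}\varrho_j$ is the probability that $\beta\in O\otimes\Z_p$ lies in the class and satisfies $|\beta|^2\equiv-n\bmod4Mp^j$. For $p\nmid2NM$ the factor equals
\[
(1-\eps(p)p^{-1-2s})\sum_{0\le j\le\operatorname{ord}_pn}\eps(p)^jp^{-2js}.
\]
For $p\mid2NM$ it is a polynomial in $p^{-s}$ over $\Q$ if $n\ne0$. If $n=0$, it is such a polynomial times $L_p(\eps,2s)$.

Suppose that $n\le0$. The Siegel--Weil formula for a definite binary form \cite{KR} says that the weight one Eisenstein series at $s=0$ is twice the genus average of the theta series. Conjugation by $t\in\widehat O^\times$ preserves $\Phi_1$, fixes $\alpha$, and multiplies $\beta$ by $t/\bar t$. Since $\operatorname{Pic}(O)=1$, the genus therefore consists of one class. In our normalization this reads
\begin{equation}\label{eq:siegel}
Z(\alpha,0)=\sum_{|\beta|^2=-n}\Phi_1(\alpha,\beta).
\end{equation}
If $n>0$, then by Hilbert reciprocity $-n$ fails to be a norm at some finite prime. One Euler factor then vanishes at $s=0$, so $Z(\alpha,0)=0$.

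We can thus define numbers $\Lambda_0,\Lambda_+\in\Q\log2+\Q\log3+\Q\log5$ by
\[
\sum_{|\alpha|^2=4}Z(\alpha,s)=2\,\frac{L(1)L(2s)}{L(0)L(1+2s)}\bigl(1+\Lambda_0s+O(s^2)\bigr),\qquad
\Lambda_+=\sum_{|\alpha|^2<4}\bigl(1-\tfrac12|\alpha|^2\bigr)Z'(\alpha,0).
\]

\emph{Step 4: conclusion.} At $s=0$ the right-hand side of \eqref{eq:key} is $1-1=0$, so $D(2)=0$. By \eqref{eq:K} and \eqref{eq:siegel}, the terms with $|\alpha|^2>4$ contribute $-4\G$ to its derivative. The whole derivative is
\[
4-2\gamma_E-2\log\frac{2\pi}{M}+2\frac{L'}{L}(1)-2\frac{L'}{L}(0)-\Lambda_0+\Lambda_+-4\G .
\]
Let $\Delta\in\{8,3\}$ be the conductor of $\eps$. The functional equation gives $\frac{L'}L(1)+\frac{L'}L(0)=\gamma_E+\log(2\pi/\Delta)$. By the formulas of Clausen and Gauss, $E(\tau_0)=\pi/\bigl(\Gamma(\frac34+\frac1{4N})\Gamma(\frac34-\frac1{4N})\bigr)^2$. Together with Lerch's formula for $L'(0)$ this gives
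\[
\lambda=\lambda_N\exp\bigl(2L'(0)/L(0)\bigr),\qquad\lambda_2=16,\quad\lambda_3=9\cdot2^{-4/3}.
\]
Inserting Proposition \ref{prop:green}, we arrive at
\begin{equation}\label{eq:exact}
H+\log\frac{4\lambda_NM}{\Delta}+\frac{\Lambda_+-\Lambda_0}{2}=\Bigl(\frac M{4\pi}\Bigr)^3\frac{D'(2)}{\|F\|^2}.\qedhere
\end{equation}
\end{proof}

\section{The constants for the quintic}\label{sec:quintic}

Now let $N=2$ and $M=5$, and let $t\sim q^{-1/5}/5$ solve $t(1-t)^4=2^8/(5^5X)$. By \cite[\S4]{BGK},
\[
h=\frac{E^2\sqrt{1-X}}{5t-1}\qquad\text{satisfies}\qquad h(5\tau)=f(\tau)-4f(2\tau).
\]
The translates $h_j(\tau)=h(\tau+j)$, $j\in\Z/5$, correspond to the five branches of $t$, and their sum is $0$. The element $S$ permutes the branches by a transposition. This transposition commutes with $j\mapsto-j$, and it exchanges adjacent indices because $TS$ has order four modulo $\pm1$. Hence
\[
h_j|T=h_{j+1},\qquad h_j|S=-h_{j^*},
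\]
where $j\mapsto j^*$ exchanges $2$ and $3$.

We first compute the one critical value that is needed.

\begin{lemma}\label{lem:symbols}
We have $L(f\otimes\chi\eps,2)=\dfrac{\sqrt{10}}{800\pi}\,w_+$.
\end{lemma}

\begin{proof}
For $v\in\Z^5$ put $h_v=\sum v_jh_j$. For a polynomial $p$ of degree at most $2$ put $\{v,p\}=\Im\int_0^{i\infty}h_v\,p\,d\tau$. We write $j$ for the $j$-th unit vector and let $\Gamma$ act on $p$ in weight $-2$.

Complex conjugation gives $\{-j,\tau^k\}=(-1)^k\{j,\tau^k\}$, and $S$ gives $\{j,p\}=\{j^*,p|S\}$. With $A_j=\{j,1\}$ and $B=\{2,\tau\}$ we obtain
\[
\{j,\tau^2\}=\tfrac12A_j,\qquad\{3,\tau\}=-B,\qquad\{j,\tau\}=0\quad(j=0,1,4).
\]
The images of the path $(0,i\infty)$ under the powers of $U=TS$ form a closed quadrilateral. The element $U$ sends $h_0\mapsto-h_1\mapsto h_3\mapsto-h_4\mapsto h_0$ and $1\mapsto2\tau^2\mapsto(2\tau-1)^2\mapsto2(\tau-1)^2$. Integrating $h_0$ and $h_1$ around the quadrilateral gives
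\[
A_0-4A_1+3A_2+4B=0,\qquad4A_1-A_2-3A_0=0 .
\]
Together with $A_0+2A_1+2A_2=0$ this yields, with $A=A_1$,
\begin{equation}\label{eq:symbol}
\{v,p_0+p_1\tau+p_2\tau^2\}=A\bigl((p_0+\tfrac12p_2)(2v_0+v_1-2v_2-2v_3+v_4)+2p_1(v_2-v_3)\bigr).
\end{equation}

Next we express $w_+=\Pi_2(1)$ through $A$. By its definition in \cite{BGK},
\[
\Pi_2=(2\pi i)^2\sum_{n\ge0}\frac{d}{ds}\Bigl(\frac{\Gamma(1+5s)}{\Gamma(1+s)^5}\Bigl(\frac z{5^5}\Bigr)^s\Bigr)\Big|_{s=n}.
\]
Hence
\[
w_+=\frac{4\pi^2}{2\pi i}\int_{\Re s=-1/10}\frac{\Gamma(1+5s)\Gamma(-s)^2}{\Gamma(1+s)^3}\,5^{-5s}\,ds
=4\pi^2\int_0^\infty{}_3F_2\Bigl(\tfrac14,\tfrac12,\tfrac34;1,1;\frac{-2^8}{5^5u(1+u)^4}\Bigr)\frac{du}{u(1+u)} .
\]
For the second equality, insert the Barnes integral of the ${}_3F_2$ and integrate over $u$.

The negative branch $t=-u$ belongs to $h_2$ on the vertical line above the fixed point $\tau_1=\frac{1+i}2$ of $U$. So $w_+=8\pi^3i\int_{\tau_1}^{i\infty}h_2\,d\tau$. We have $U0=\infty$, $h_2|U=-h_2$ and $\tau|U^{-1}=1-\tau$. Splitting the path at $\tau_1$ therefore gives $\int_0^{i\infty}h_2\,\tau\,d\tau=\int_{\tau_1}^{i\infty}h_2\,d\tau$. Thus
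\begin{equation}\label{eq:wA}
w_+=-8\pi^3B=-16\pi^3A .
\end{equation}

Finally, $\chi\eps$ is odd of conductor $40$, with Gauss sum $i\sqrt{40}$. Therefore
\[
-\sqrt{40}\,\frac{25}{4\pi^2}\,L(f\otimes\chi\eps,2)=\sum_{u\bmod40}\chi\eps(u)\,\Im\int_{u/8}^{i\infty}h\cdot(\tau-\tfrac u8)\,d\tau
=2\sum_{u=1,3}\Im\int_{u/8}^{i\infty}h_{v(u)}\cdot(\tau-\tfrac u8)\,d\tau,
\]
where $v(u)_j=\chi(u+8j)$. We evaluate the last two integrals by repeating the step
\[
\int_r^{i\infty}h_vp=\int_0^{i\infty}h_vp+\int_{Sr}^{i\infty}(h_v|S)(p|S),
\]
each time followed by a translation. The translations are by $-4$ for $u=1$, and by $-1,1,-1$ for $u=3$. By \eqref{eq:symbol} the terms are
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|r}
u&v&p&\{v,p\}/A\\ \hline
1&(1,1,-1,0,-1)&\tau-\frac18&-5/2\\
&(1,-1,-1,0,1)&\tau-\frac14\tau^2&-5/2\\ \hline
3&(-1,1,1,-1,0)&\tau-\frac38&35/8\\
&(-1,1,-1,0,1)&\frac14+\frac12\tau-\frac34\tau^2&-5/4\\
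&(-1,1,-1,0,1)&-\frac38+\frac12\tau+\frac12\tau^2&-5/4\\
&(-1,0,1,-1,1)&\tau-\frac34\tau^2&35/8
\end{array}
\]
They add up to $\frac54A$. So $L(f\otimes\chi\eps,2)=-\pi^2A/(5\sqrt{10})$, and \eqref{eq:wA} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:quintic}
The mixed periods of the quintic at the conifold point satisfy
\[
1+\frac1{2\pi i\sqrt5\,w_-}\det\begin{pmatrix}b&c\\w_-&a_-\end{pmatrix}=-\frac53\log5-\frac{125}6\,\frac{2\pi i\sqrt5\,L'(f\otimes\chi,2)}{w_-}.
\]
\end{theorem}

\begin{proof}
We evaluate each term of \eqref{eq:exact}.

\emph{The Petersson norm.} We have $|Y|^2=\frac15\sum|5t-1|^{-2}$, summed over the branches. On the two branches that collide, $(5t-1)^2\sim-\frac85v$. So $\mu=\frac14$. Comparing Proposition \ref{prop:green} with \eqref{eq:kappa5} gives
\begin{equation}\label{eq:norm}
iw_+w_-=2560\,\pi^6\,\|F\|^2 .
\end{equation}

\emph{The Dirichlet series.} The form $f(\tau)-4f(2\tau)$ has Atkin--Lehner eigenvalue $-1$ at $2$. So $\psi$ is the non-trivial quadratic character $\chi(|x|^2)$ of $\mathbb F_{25}^\times$, and $g=f\otimes\chi$. The factor in \eqref{eq:euler} is $P(s)=(1+2^{2-s})/(1+5^{3-2s})$, and $L(1)=\pi/2\sqrt2$. By \eqref{eq:norm} and Lemma \ref{lem:symbols}, $L(g\otimes\eps,2)\ne0$. Hence $L(g,2)=0$ and
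\begin{equation}\label{eq:Dprime}
D'(2)=\frac{10\sqrt2}{3\pi}\,L'(f\otimes\chi,2)\,L(f\otimes\chi\eps,2).
\end{equation}

\emph{The logarithms.} For $t_1,t_2\in(O/5)^\times$, the map $x\mapsto t_1xt_2$ multiplies $\alpha$ by $t_1t_2$ and $\beta$ by $t_1\bar t_2$. Since $\psi$ is trivial on elements of norm one, Hilbert's Theorem 90 shows that on its support $\Phi_1$ depends only on $|\alpha|^2\bmod5$.

The vector $\omega$ is proportional to $h_2-h_3$, so $\phi(T^{\pm1})=-\frac12$ and $\phi(T^{\pm2})=0$. Moreover $\phi(T^aST^bS)=2\phi(T^a)\phi(T^b)-\phi(T^{a+b})$. Evaluating at $T^2ST^{-2}S^{-1}$, $T$, $T^2$, $TSTS^{-1}$ and $1$, we find
\[
\Phi_1=-1,\ -\tfrac12,\ 0,\ \tfrac12,\ 1\qquad\text{for}\qquad|\alpha|^2\equiv0,\ 1,\ 2,\ 3,\ 4\pmod5 .
\]

In \eqref{eq:local} we can therefore combine all classes with $|\beta|^2\equiv-n\bmod20$. Write $n=2^kn'$ with $n'$ odd, and put $k=\infty$ if $n=0$. At $p=2$ we get $\varrho_j=\frac14$ for $j\le k$ and $\varrho_j=\frac14(1-\eps(n'))$ for $j>k$. At $p=5$ we get $\varrho_j=\frac6{25}$ if $5\nmid n$. For $n=0$ the $\varrho_j$ at $p=5$ are $\frac1{25},\frac15,\frac1{25},\frac15,\dots$. Thus
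\begin{align*}
Z(\pm2,s)&=\frac{L(1)L(2s)}{L(1+2s)}\;2^{-s}\,\frac{1+5^{1-2s}}{5+5^{-2s}},\\
Z(\alpha,s)&=\Phi_1\cdot\frac{L(1)}{L(1+2s)}\,\frac{6\cdot2^{-s}}{5+5^{-2s}}\,\bigl(1-2^{-(2k+1)s}\bigr)\sum_{j\mid n'}\eps(j)j^{-2s}\qquad(1\le n\le4).
\end{align*}
As $L(0)=1$, the first line gives $\Lambda_0=-\log2-\frac43\log5$.

For $n=1,2,3,4$ there are $4,2,2,1$ elements $\alpha$, and $Z'(\alpha,0)/\log2$ equals $\frac12,0,-1,-5$. The weights $1-\frac12|\alpha|^2$ are $-\frac12,0,\frac12,1$. So $\Lambda_+=-7\log2$, and the left-hand side of \eqref{eq:exact} is
\[
H+\log40-3\log2+\tfrac23\log5=H+\tfrac53\log5 .
\]

By \eqref{eq:norm}, \eqref{eq:Dprime} and Lemma \ref{lem:symbols}, the right-hand side of \eqref{eq:exact} is
\[
\frac{125}{64\pi^3}\cdot\frac{10\sqrt2}{3\pi}\cdot\frac{\sqrt{10}\,w_+}{800\pi}\cdot\frac{2560\pi^6}{iw_+w_-}\,L'(f\otimes\chi,2)=-\frac{125}6\,\frac{2\pi i\sqrt5\,L'(f\otimes\chi,2)}{w_-}.\qedhere
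\]
\end{proof}

\section{Outlook}\label{sec:outlook}

One would like to have a formula as explicit as \eqref{eq:main} for all fourteen families. We fall short of this in two respects.

\subsection*{The constants}
Equation \eqref{eq:exact} determines the $r_p$ through finitely many local densities, but we have evaluated them only for the quintic. For the other nine families we have also not identified the twist $\psi_0$. We expect it to be governed by the field of definition of the two rulings at the node.

\subsection*{The four remaining families}
For $(a_1,a_2)=(\frac12,\frac12)$ the natural group has two cusps. For $(\frac16,\frac12)$ the matrix $\rho(T)$ has a non-primitive eigenvalue. We expect the argument to extend to these two cases, but have not carried this out.

For the last two families even the modularity of the periods is not covered by \cite{BGK}. The family $(\frac1{12},\frac5{12})$ corresponds to $(N,M)=(2,12)$. Proposition \ref{prop:green} holds for it with the same proof, but $F$ does not appear to be a congruence form. For $(\frac16,\frac16)$ the holomorphic period at $z=1$ is the Ap\'ery number of index $-\frac16$, in the interpolation of \cite{GoZ}. This suggests a fibering over $X_0(6)$.

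\appendix

\section{The modular forms for the ten families}\label{app}

With $t$ as in Section \ref{sec:quintic}, the forms $h$ are
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|l}
M&h\\ \hline
2&E^2\,\upsilon^{1/2}/(1+C\upsilon)\\
3,4,6&E^2\,\bigl(\upsilon^{1/M}+C^{1-2/M}\upsilon^{1-1/M}\bigr)/(1+C\upsilon)\\
5&E^2\sqrt{1-X}\,/\,(5t-1)\\
8&E^2\sqrt{1-X}\;(X/2^8)^{1/8}\,(1-X^{1/4})^{-1/2}\\
10&E^2\sqrt{1-X}\,\sqrt{5t}\,/\,(5t-1)
\end{array}
\]
They come from the integrands in \cite[Appendix A]{BGK}, where the levels $NM^2$ are listed.

In each case $h/(E^2\sqrt{1-X})$ solves \eqref{eq:Y} in $w=1/X$. For $M=2,3,4,6$ this is the formula ${}_2F_1(a,1-a;\frac12;\sin^2\vartheta)=\cos((2a-1)\vartheta)/\cos\vartheta$. For $M=5,8,10$ it follows from Lagrange inversion and the binomial theorem. Up to a rescaling of $w$, the holomorphic solutions have coefficients $\binom{5k}{k}$, $\binom{8k}{4k}$ and $\binom{-k-1/2}{4k}$.

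The coefficients of $h$ are rational, because $C^{1-2/M}\in\{4,8,16,3,9\}$ in the cases that occur. For $M=2,3,4,6$ the element $S$ maps $h(\tau+k)$ to $h(\tau-k)$. For $M=5,8,10$ the translates of $h$ are $E^2\sqrt{1-X}$ times the branches of one algebraic function, so $S$ permutes them up to sign.

It remains to see that $h$ is a congruence form. For $M=2,3,4,6$ the function $\upsilon^{1/M}$ is an eta quotient with integral exponents. For $M=5$ we use that $t(5\tau)$ is modular of level $50$ \cite{BGK}. For $M=10$ we use in addition that $\sqrt t$ is a constant multiple of $(1+C\upsilon)\,\upsilon^{-1/2}(1-t)^{-2}$. For $M=8$ we have $X^{1/4}=4\eta(\tau)^2\eta(2\tau)^2/E$. In terms of the Jacobi theta constants, with $\vartheta_3(\tau)=\sum q^{n^2/2}$, the duplication formulas give
\[
E-4\eta(\tau)^2\eta(2\tau)^2=\bigl(\vartheta_4(\tau)\vartheta_3(2\tau)-\vartheta_3(\tau)\vartheta_2(2\tau)\bigr)^2 .
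\]
So $X^{1/8}(1-X^{1/4})^{-1/2}$ is a quotient of products of eta and theta functions.

\begin{thebibliography}{99}

\bibitem{Beilinson} A. Beilinson, \emph{Height pairing and nearby cycles}, arXiv:2301.02630.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{BdJS} S. Bloch, R. de Jong and E. C. Sert\"oz, \emph{Computing heights via limits of Hodge structures}, arXiv:2208.00017.

\bibitem{Thesis} K. B\"onisch, \emph{Modularity of special motives of rank four associated with Calabi-Yau threefolds}, PhD thesis, Bonn, 2023.

\bibitem{BGK} K. B\"onisch, V. Golyshev and A. Klemm, \emph{Fibering out Calabi-Yau motives}, arXiv:2510.03939.

\bibitem{BKSZ} K. B\"onisch, A. Klemm, E. Scheidegger and D. Zagier, \emph{D-brane masses at special fibres of hypergeometric families of Calabi-Yau threefolds, modular forms, and periods}, arXiv:2203.09426.

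\bibitem{BKP} K. Bringmann, B. Kane and A.-M. von Pippich, \emph{Regularized inner products of meromorphic modular forms and higher Green's functions}, arXiv:1409.0793.

\bibitem{BEY} J. H. Bruinier, S. Ehlen and T. Yang, \emph{CM values of higher automorphic Green functions for orthogonal groups}, Invent. Math. 225 (2021).

\bibitem{DM} C. Doran and A. Malmendier, \emph{Calabi-Yau manifolds realizing symplectically rigid monodromy tuples}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{GoZ} V. Golyshev and D. Zagier, \emph{Interpolated Ap\'ery numbers, quasiperiods of modular forms, and motivic gamma functions}, Proc. Sympos. Pure Math. 103 (2021).

\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem{Kondo} T. Kondo, \emph{On Gaussian sums attached to the general linear groups over finite fields}, J. Math. Soc. Japan 15 (1963).

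\bibitem{KR} S. Kudla and S. Rallis, \emph{On the Weil-Siegel formula}, J. Reine Angew. Math. 387 (1988).

\bibitem{Qiu} C. Qiu, \emph{Modularity and heights of CM cycles on Kuga-Sato varieties}, arXiv:2105.12561.

\bibitem{Ribet} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601 (1977).

\bibitem{Schoen} C. Schoen, \emph{On the geometry of a special determinantal hypersurface associated to the Mumford-Horrocks vector bundle}, J. Reine Angew. Math. 364 (1986).

\bibitem{Shimura} G. Shimura, \emph{On some arithmetic properties of modular forms of one and several variables}, Ann. of Math. 102 (1975).

\bibitem{Zhang} S. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).

\bibitem{Zucker} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

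\end{thebibliography}

\end{document}
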